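# The kernel of the reciprocity map for varieties over p-adic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every smooth projective variety over a $p$-adic field, the kernel of the reciprocity map of class field theory is the direct sum of a finite group and a divisible group. The $p$-primary part of this statement was open in dimension at least three. The main step shows that the integral points of a regular scheme are generated, in Suslin homology, by points of bounded degree. As a by-product we prove Colliot-Thélène's conjecture on the Albanese kernel for all varieties with a regular proper model, in particular for all surfaces.

## 1. Introduction

Let $k$ be a finite extension of $\mathbb Q_p$, with ring of integers $R$, uniformizer $\pi$ and residue field $\kappa$. Let $X$ be a smooth projective geometrically connected $k$-variety of dimension $d\ge1$. Its class group is
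$$SK_1(X)=\operatorname{coker}\Big(\bigoplus_{C\subset X}K_2(k(C))\to\bigoplus_{x\in X}k(x)^\times\Big),$$
where $C$ runs over integral curves and $x$ over closed points. Local class field theory gives the reciprocity map
$$\rho_X:SK_1(X)\to\pi_1^{\rm ab}(X).$$
Let $V(X)$ be the kernel of the norm $SK_1(X)\to k^\times$. Call an abelian group *finite plus divisible* if it is the direct sum of a finite group and a divisible group.

Every divisible subgroup lies in $\ker\rho_X$, and the kernel need not be divisible [Sat]. The basic finiteness problem of the theory is whether $\ker\rho_X$ is always finite plus divisible.

### Previous results

- For curves the kernel is divisible and $V(X)$ is finite plus divisible (Bloch [Bl], Saito [Sa]).
- The answer is positive for surfaces and for varieties with good reduction (Jannsen–Saito [JS1, JS2]; see [GKR, §1]). It is also positive for products of curves with split semistable reduction (Yamazaki [Ya1]).
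- In general, the kernel is the direct sum of a finite group and a group divisible by all integers **prime to $p$** (Forré [Fo]).
- Gupta–Krishna–Rathore [GKR] extended the results of Jannsen–Saito and Forré to open varieties.

Lüders's 2026 survey [Lü] describes the $p$-part in dimension greater than two as the remaining open problem for smooth projective varieties.

### New results

**Theorem A.** *Let $X$ have any dimension and any reduction type.*

1. *There is an $N$ such that $SK_1(X)$ is generated by the groups $k(x)^\times$ with $[k(x):k]\le N$.*
2. *$SK_1(X)/n$ is finite for every $n\ge1$.*
3. *$V(X)$ and $\ker\rho_X$ are finite plus divisible.*

Corollary 4.1 extends (3) to open varieties. We do not compute the finite summand.

For a finite extension $L/k$, let $R_L$ be its ring of integers. An *integral point* of an $R$-scheme $\mathcal Y$ is a closed point $y$ of the generic fibre that extends to a map $\operatorname{Spec}R_{k(y)}\to\mathcal Y$. Theorem A rests on the following result.

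**Theorem B.** *Let $\mathcal Y$ be a regular, flat, separated $R$-scheme of finite type, with generic fibre $Y$. There is an $N$ such that every integral point of $\mathcal Y$ equals, in the Suslin homology $H_0^S(Y)$, a $\mathbb Z$-linear combination of integral points of degree at most $N$.*

Theorem B also applies to the Albanese kernel $T(X)\subset CH_0(X)$, which Colliot-Thélène [CT1] conjectured to be finite plus divisible. The prime-to-$p$ part is due to Saito–Sato [SS, CT2]. The full conjecture was known only for special classes, such as products of curves and surfaces dominated by them, under ordinarity hypotheses [RS, GL, GR].

**Theorem C.**

1. *For every $X$, the group $T(X)$ is the direct sum of a divisible group and a group of finite exponent.*
2. *If $X$ has a regular proper flat model over $R$, then $CH_0(X)$ is generated by points of bounded degree and $T(X)$ is finite plus divisible. This applies to every surface.*

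In dimension at least three we do not prove (2) without a regular model. Theorem A needs no such hypothesis.

### Method

We start from the idea of Gazaki–Rathore [GR]. To pass finiteness along a generically finite cover, they discard the locus where the cover is bad and work in the Suslin homology of the open variety that remains. They also use that $SK_1$ of a curve $C$ occurs in the Suslin homology of $C\times\mathbb G_m$.

We apply this to $X\times\mathbb G_m$ and a de Jong alteration of $X$. Their pull–push argument loses the degree of the cover, which may be divisible by $p$. We avoid this loss by using unramified twists of the cover and Neukirch's Frobenius lifts.

For Theorem B we adapt Deligne's device [De] of replacing a point of degree $n$ over a finite field by points of degree $O(\log n)$. The construction of a relative curve through an integral point follows ideas of Bloch and of Gabber–Liu–Lorenzini; see [KEW, §4] and [GLL].

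### Conventions

Schemes are separated and of finite type over $k$ or $R$, except for Néron models. Write $h(Y)=H_0^S(Y)$. By [Sch, Theorem 5.1], this is the group of zero-cycles on $Y$ modulo the cycles $\phi_*\operatorname{div}f$. Here $\phi:C\to Y$ is a morphism from a smooth curve with smooth completion $\bar C$, and $f=1$ on $D=\bar C\setminus C$. We use these standard facts.

- $h$ is covariant for finite correspondences of smooth varieties, and $h(Y)=CH_0(Y)$ for proper $Y$.
- $h(C)=\operatorname{Pic}(\bar C,D)$, the group of line bundles trivialized along $D$. If $C$ is connected and has a rational point, its degree-zero part is $J(k)$, where $J$ is the generalized Jacobian, a semi-abelian variety.
- If $Y$ is smooth and $U\subset Y$ is dense and open, then $h(U)\to h(Y)$ is surjective. Indeed, any point can be moved along a smooth curve meeting $U$.

## 2. Proof of Theorem B

### 2.1. Charts

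We may assume that $\mathcal Y$ is connected and that $d=\dim Y\ge1$. A *chart* is an affine open subscheme with a quasi-finite map $t=(t_1,\dots,t_d)$ to $\mathbb A^d_R$ such that all fibres of the sheaf $\Omega_{\mathcal Y/\mathbb A^d}$ have dimension at most $1$.

Every closed point of the special fibre lies in a chart. Its local ring is regular of dimension $d+1$, with maximal ideal $\mathfrak n$, say. By prime avoidance, choose $t_i\in\mathfrak n$ successively outside $\mathfrak n^2+(t_1,\dots,t_{i-1})$ and outside the minimal primes of $(\pi,t_1,\dots,t_{i-1})$. The quotient by $(\pi,t_1,\dots,t_d)$ is an Artinian quotient of a discrete valuation ring, with residue field separable over $\kappa$. So both conditions hold at the point, and both are open.

Finitely many charts cover the special fibre, and each integral point is integral on one of them. We may therefore assume that $\mathcal Y$ is a chart. If $\mathcal Y$ is smooth over $R$, we take $t$ étale. Fix a bound $\delta$ for the degrees of the fibres of $t$. Fix also a closed embedding of $Y$ in an affine space, with the $t_i$ among the coordinates.

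### 2.2. A relative curve through a point

Let $y$ be an integral point with residue field $L$ of degree $n$. Write $R_L=R[\theta]=R[s]/(g)$, with $g$ monic of degree $n$. Write $t_i(y)=P_i(\theta)$ with $P_i\in R[s]$ of degree less than $n$, and put $f_i=t_i-P_i(s)$. The pair $(y,\theta)$ embeds $Z=\operatorname{Spec}R_L$ in $\mathcal Y\times_R\mathbb A^1_R$. Let $z$ be its closed point.

Consider the map on Zariski cotangent spaces at $z$ induced by $\mathcal Y\times\mathbb A^1\to\mathbb A^d\times\mathbb A^1$. Both spaces have dimension $d+2$ over the residue field of $L$. The cokernel has dimension at most $1$, hence so does the kernel.

The elements $f_1,\dots,f_d,g$ cut out the regular scheme $Z$ in $\mathbb A^{d+1}_R$, so they are independent in the source. If the kernel contains some $\sum a_if_i$ with $a_j\ne0$, replace $P_j$ by $P_j+g$. Now $\deg P_i\le n$, and $f_1,\dots,f_d$ are independent in the target. Thus
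$$\{f_1=\dots=f_d=0\}\subset\mathcal Y\times\mathbb A^1$$
contains $Z$ and is regular of dimension $2$ at $z$.

Let $\mathcal C$ be its reduced irreducible component through $z$. It is quasi-finite and dominant over $\mathbb A^1_R$, and its function field $K$ satisfies $[K:k(s)]\le\delta$. If $t$ is étale, $\mathcal C$ is smooth over $R$.

Let $C$ be the normalization of $\mathcal C_k$, with completion $\bar C$ and reduced boundary $D$. By Bézout's inequality, $\mathcal C_k$ has degree at most $n^d\deg Y$. A geometric component of degree $e$ has genus at most $e^2$ and at most $e$ branches at infinity. Hence
$$\chi(\bar C,\mathcal O(-D))\ge-c,\qquad c:=2(n^d\deg Y)^2.\tag{1}$$

By Zariski's main theorem, the normalization of $\mathcal C$ is open in the normalization of $\mathbb P^1_R$ in $K$. On the latter scheme $Z$ is an effective relative Cartier divisor. By [BLR, §6.7, Theorem 1] we can contract the components of the special fibre that do not meet $Z$. We obtain a normal projective flat $R$-curve $\bar{\mathcal C}$ with generic fibre $\bar C$. It agrees with $\mathcal C$ near $z$, and **every component of its special fibre passes through $z$**. These components correspond to extensions of the Gauss valuation of $k(s)$, so their multiplicities are at most $\delta$.

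Let $\mathcal D\subset\bar{\mathcal C}$ be the reduced closure of $D$. It is disjoint from $Z$. A regular function on $\mathcal Y$ pulls back to a rational function on $\bar{\mathcal C}$ that is regular on $C$ and at $z$. It therefore has no vertical polar component. By normality, $C\to Y$ extends to
$$\bar{\mathcal C}\setminus\mathcal D\longrightarrow\mathcal Y.\tag{2}$$

### 2.3. Lifting from the special fibre

Let $F$ be the reduced special fibre of $\bar{\mathcal C}$. Put $\Delta=F\cap\mathcal D$ (scheme-theoretically), and let $\mathcal J$ be the ideal of $F\cup\mathcal D$.

Call a closed point of $F\setminus\Delta$ *good* if $F$ and $\bar{\mathcal C}$ are regular there. All but finitely many closed points are good. The good points generate $\operatorname{Pic}(F,\Delta)$, since a trivialization along $\Delta$ extends to a neighbourhood of any finite set containing $\Delta$.

A *lift* of a good point $x$ is an effective Cartier divisor on $\bar{\mathcal C}$ whose intersection with $F$ is the reduced point $x$. Lifts exist: lift a local parameter of $F$ at $x$ and use that $R$ is henselian. Each lift has the form $\operatorname{Spec}R_{L'}$. The field $L'$ has residue field $\kappa(x)$, and its ramification index is the multiplicity of the component through $x$. By (2), a lift maps to a multiple of an integral point of $\mathcal Y$.

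**Lemma 2.1.** *Let $S$ be a set of good points such that:*

- *(a) $S$ generates $\operatorname{Pic}(F,\Delta)$;*
- *(b) for some reduced effective divisor $E$ supported in $S$, we have $H^1(\bar{\mathcal C},\mathcal J\otimes\mathcal L)=0$ for all line bundles $\mathcal L$ with $\mathcal L|_F\cong\mathcal O_F(E)$.*

*Then $[y]\in h(Y)$ is a combination of images of lifts of points of $S$.*

*Proof.* The map $\operatorname{Pic}(\bar{\mathcal C},\mathcal D)\to h(C)\to h(Y)$ sends $[Z]$ to $[y]$. So it suffices to show that these lifts generate $\operatorname{Pic}(\bar{\mathcal C},\mathcal D)$.

Take a class $(\mathcal L,\tau)$. By (a), after adding a combination of lifts we may assume that it restricts to the class of $E$ in $\operatorname{Pic}(F,\Delta)$. The canonical section of $\mathcal O_F(E)$ and the trivialization $\tau$ then glue to a section of $\mathcal L$ on $F\cup\mathcal D$. By (b), this section extends to $\bar{\mathcal C}$. Its zero scheme represents $(\mathcal L,\tau)$, is finite over $R$, and meets $F$ in $E$. Since $R$ is henselian, it is a disjoint union of lifts of the points of $E$. ∎

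**Corollary 2.2.** *Every integral point is a combination in $h(Y)$ of integral points of ramification index at most $\delta$.*

*Proof.* Let $S$ consist of all good points. By Nakayama's lemma, (b) can be checked on $\mathcal J/\pi\mathcal J$. This sheaf has a finite filtration whose quotients have finite support or are torsion-free of rank one on a component of $F$. So (b) holds once $E$ has large degree on every component. ∎

### 2.4. The smooth case

**Proposition 2.3.** *Suppose $t$ is étale. There is a constant $A$, depending only on the chart, such that every integral point of degree $n$ is a combination in $h(Y)$ of integral points of degree at most $A\log(n+1)$.*

*Proof.* Now $\bar{\mathcal C}$ is smooth at $z$. Its special fibre is therefore irreducible and generically reduced. It has no embedded points because $\bar{\mathcal C}$ is normal, so it equals the integral curve $F$.

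Let $\mathcal I$ be the ideal of $\mathcal D$. Since $\mathcal D$ is flat over $R$, we have $\mathcal J=\pi\mathcal I\cong\mathcal I$, and $I=\mathcal I/\pi\mathcal I$ is the ideal of $\Delta$ in $F$. By (1) and flatness,
$$\chi(\mathcal O_F)\ge\chi(I)\ge-c.$$

*Condition (b).* If $H^1(F,I(E))\neq0$, duality gives an injection $I(E)\to\omega_F$ with finite cokernel. Then
$$\deg E-c\le\chi(\omega_F)=-\chi(\mathcal O_F)\le c.$$
So (b) holds whenever $\deg E>2c$.

*A ray class group.* Let $\nu:\tilde F\to F$ be the normalization. Let $\mathbb F_q$ be its field of constants and $\gamma$ its genus. Then $[\mathbb F_q:\kappa]\le\delta$ and $\gamma\le c+1$. The sheaf $Q=\nu_*\mathcal O_{\tilde F}/I$ is supported exactly at the points that are not good, and $\dim_\kappa Q\le c+\delta$.

The annihilator of $Q$ in $\mathcal O_F$ is an ideal of $\nu_*\mathcal O_{\tilde F}$ contained in $I$. It defines an effective divisor $\mathfrak m$ on $\tilde F$, whose complement $F^\circ$ is the good locus. The quotient of $\mathcal O_F$ by this annihilator embeds in $\operatorname{End}_\kappa Q$. Hence
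$$\deg\mathfrak m\le(c+\delta)^2+(c+\delta).$$
A function congruent to $1$ modulo $\mathfrak m$ lies in $1+I$ at every point that is not good. So the ray class group $\operatorname{Pic}(\tilde F,\mathfrak m)$ surjects onto $\operatorname{Pic}(F,\Delta)$, compatibly with the classes of good points.

*Condition (a).* Put $b=2\gamma+2\deg\mathfrak m+2c$. This is bounded by a polynomial in $n$. Regard a point of $F^\circ(\mathbb F_{q^j})$ as a divisor of degree $j$ over $\mathbb F_q$. Weil's Riemann hypothesis for curves and their ray class $L$-functions [Ro, Ch. 9] gives
$$\#F^\circ(\mathbb F_{q^j})\ge q^j-bq^{j/2},\qquad\Big|\sum_{x\in F^\circ(\mathbb F_{q^j})}\psi(x)\Big|\le bq^{j/2}.\tag{3}$$
Here $\psi$ is any finite-order character of $\operatorname{Pic}(\tilde F,\mathfrak m)$ that is nontrivial in degree zero.

Let $r$ be the least integer with $2^{r/2}>2b$. For $j\ge r$ we get $\#F^\circ(\mathbb F_{q^j})>bq^{j/2}$. Let $S$ be the set of good points of degree at most $r+1$ over $\mathbb F_q$.

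The subgroup generated by $S$ contains classes of degrees $r$ and $r+1$. So the finite group $\operatorname{Pic}^0(\tilde F,\mathfrak m)$ surjects onto $\operatorname{Pic}(\tilde F,\mathfrak m)/\langle S\rangle$. A nontrivial character of this quotient would contradict (3) for $j=r$. This proves (a).

The divisor $E=\sum_{x\in S}x$ has degree greater than $2c$, which gives (b). The lifts of points of $S$ are unramified of degree at most $\delta(r+1)=O(\log(n+1))$. Now apply Lemma 2.1. ∎

Choose $N$ such that $A\log(n+1)<n$ for all $n>N$. Induction on $n$ proves Theorem B for all smooth $R$-schemes.

### 2.5. The general case

By Corollary 2.2 it suffices to treat points with a fixed ramification index $e\le\delta$. Let $\mathcal M$ be the affine $R$-scheme of finite type representing
$$A\longmapsto\{(g,\phi):g\in A[s]\text{ monic of degree }e,\ \phi\in\mathcal Y(A[s]/(g))\}.$$
It is a Weil restriction along a finite free cover of $\mathbb A^e_R$. Its generic fibre $M$ is smooth because $Y$ is [BLR, §7.6].

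The universal pair is a finite correspondence from $M$ to $Y$. It induces a map $h(M)\to h(Y)$, which sends an integral point of degree at most $N$ to a sum of integral points of degree at most $eN$.

Let $y$ be an integral point of ramification index $e$. Let $L_0$ be the maximal unramified subextension of $L=k(y)$. Then $R_L=R_{L_0}[s]/(g)$ with $\deg g=e$. So $[y]$ is the image of the class of a point of $\mathcal M(R_{L_0})$.

By Néron's smoothening theorem [BLR, §3.1, Theorem 3], there is a smooth $R$-scheme $\mathcal M'\to\mathcal M$ of finite type, with generic fibre $M$, to which all unramified integral points of $\mathcal M$ lift. Applying §2.4 to $\mathcal M'$ finishes the proof of Theorem B. ∎

## 3. From bounded degree to finiteness

For an abelian group $H$, let $H'$ be its largest subgroup that is $\ell$-divisible for all primes $\ell\ne p$. Call $H$ *small* if $H/pH'$ is finitely generated. Quotients of small groups are small. If $H$ is small, then $H/\ell$ is finite for every prime $\ell$, so $H/n$ is finite for every $n$.

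**Local coordinates.** Let $Y$ be smooth over $k$ and $y_0\in Y(k)$. Let $t$ be a system of étale coordinates vanishing at $y_0$. After dividing $t$ by any sufficiently large power of $p$, it extends to an étale map $t:\mathcal V\to\mathbb A^d_R$, where $\mathcal V_k$ is a neighbourhood of $y_0$ and $y_0\in\mathcal V(R)$. To see this, write $Y$ near $y_0$ as a hypersurface
$$w+(\text{terms of order}\ge2\text{ in }t,w)=0$$
and rescale all the variables.

Hensel's lemma gives a section $\sigma:B=\pi R^d\to Y(k)$ of $t$, with open image and $\sigma(0)=y_0$. For $u\in B$ and $v\in R^d$, pull back $\mathcal V$ along $s\mapsto u+sv$. Let $\mathcal C_{u,v}$ be the connected component containing the points
$$x_s=(s,\sigma(u+sv)),\qquad s\in\pi R.$$
It is a smooth $R$-curve, and $x_s\equiv x_0\pmod s$.

We also use a standard property of formal groups. For a smooth commutative $R$-group scheme $\mathcal N$ and $0\ne s\in p^2R$, the logarithm is an isomorphism
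$$\ker\big(\mathcal N(R)\to\mathcal N(R/s)\big)\cong s\operatorname{Lie}\mathcal N.\tag{4}$$

**Lemma 3.1.** *The map $Y(k)\to h(Y)/p\,h(Y)'$ is locally constant.*

*Proof.* Let $J$ be the generalized Jacobian of the generic fibre of $\mathcal C_{0,v}$. It has a Néron model $\mathcal N$, locally of finite type [BLR, §10.2, Theorem 2]. The map $x\mapsto[x]-[x_0]$ extends to $\mathcal C_{0,v}\to\mathcal N$.

By (4), $[x_{p^3}]-[x_0]$ lies in $p\Gamma$, where $\Gamma\cong p^2\operatorname{Lie}\mathcal N$ is a subgroup of $J(k)$. As $\Gamma$ is a $\mathbb Z_p$-module, it maps into $h(Y)'$. Thus $[\sigma(p^3v)]-[y_0]\in p\,h(Y)'$ for all $v\in R^d$. ∎

**Proposition 3.2.** *Let $\mathcal Y_1,\dots,\mathcal Y_r$ be regular flat $R$-schemes, with homomorphisms $h(Y_i)\to H$. If the images of their integral points generate $H$, then $H$ is small.*

*Proof.* The field $k$ has finitely many extensions of each degree. By Theorem B, $H$ is therefore generated by the images of finitely many compact sets $\mathcal Y_i(R_L)$. By Lemma 3.1 over $L$, each has finite image in $H/pH'$. ∎

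**Lemma 3.3.** *Let $T\subset H$ be abelian groups. Suppose that $(H/T)_{\rm tors}$ is finite and that every homomorphism $H\to\mathbb Z_p$ kills $T$.*

1. *If $mH$ lies in a small subgroup of $H$ for some $m\ge1$, then $T$ is the direct sum of a divisible group and a group of finite exponent.*
2. *If $H$ is small, then $T$ is finite plus divisible.*

*Proof.* Let $H_1\supset mH$ be small, and put
$$P=(H_1/H_1')\times\varprojlim_rH_1/p^r.$$
The factors are finitely generated over $\mathbb Z$ and $\mathbb Z_p$ respectively. So $P_{\rm tors}$ is finite, and homomorphisms $P\to\mathbb Z_p$ detect every non-torsion element.

Hence the map $H\to P$, $x\mapsto mx$, sends $T$ into $P_{\rm tors}$. With $m'=|P_{\rm tors}|$, we get $m'mT\subset nH$ for all prime powers $n$, and so for all $n$.

Let $w=|(H/T)_{\rm tors}|$. If $nx\in T$, then $wx\in T$. So $M=wm'm$ satisfies $MT\subset nT$ for all $n$. In particular $MT\subset nMT$. Thus $MT$ is divisible and $T\cong MT\oplus T/M$.

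If $H$ is small, the exact sequence $(H/T)[M]\to T/M\to H/M$ shows that $T/M$ is finite. ∎

## 4. Proof of Theorem A

For $x\in X(L)$ and $a\in L^\times$, let $\{x,a\}_L\in SK_1(X)$ be the class of $N_{L/k(x)}(a)$ at the closed point underlying $x$. For a finite extension $L_1/L$ and $a\in L_1^\times$ we have
$$\{x,a\}_{L_1}=\{x,N_{L_1/L}\,a\}_L.\tag{5}$$

Let $\mathcal X$ be an integral projective flat model of $X$. By de Jong [dJ, Theorem 5.13, Corollary 5.15], there is a proper surjection $f:\mathcal X'\to\mathcal X$ with the following properties: $\mathcal X'$ is regular and integral, a finite group $G$ acts on $\mathcal X'$ over $\mathcal X$, and the function field extension is Galois with group $G$. Choose a dense open $U\subset X$ over which $U'=f^{-1}(U)$ is a $G$-torsor.

**Step 1: passage to the open variety.** The rule $(x,a)\mapsto\{x,a\}$ defines a surjection
$$h(X\times\mathbb G_m)\to SK_1(X).$$
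To check the relations, let $(\phi,a):C\to X\times\mathbb G_m$ be a smooth curve, and let $g$ be a rational function equal to $1$ on $\bar C\setminus C$. The map $\phi$ extends to $\bar C$. With a suitable sign convention, the tame symbol of $\{a,g\}$ is $a(x)^{\operatorname{ord}_xg}$ at $x\in C$ and is $1$ on the boundary. So $\operatorname{div}g$ maps to zero.

Since $h(U\times\mathbb G_m)\to h(X\times\mathbb G_m)$ is surjective, the symbols with $x\in U(L)$ generate $SK_1(X)$.

**Step 2: making the torsor unramified.** Let $x\in U(L)$, and let $M/L$ be a finite Galois extension splitting the torsor $x^*U'$. We claim that $L^\times$ is generated by the norms of uniformizers of finite extensions $L_1/L$ for which $ML_1/L_1$ is unramified.

Taking $L_1=M$ gives all of $N_{M/L}M^\times$, since uniformizers generate $M^\times$. The reciprocity map $\operatorname{Gal}(M/L)\to L^\times/N_{M/L}M^\times$ is surjective. In Neukirch's construction [Ne, Ch. IV, §§4–6], it sends an automorphism to the norm of a uniformizer of the fixed field $L_1$ of a Frobenius lift to $M^{\rm nr}$. This field is finite over $L$ and satisfies $L_1^{\rm nr}=M^{\rm nr}$. The claim follows.

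By (5), $SK_1(X)$ is generated by the symbols
$$\{x,\varpi\}_L,\qquad x\in U(L),\quad x^*U'\text{ unramified},\quad\varpi\text{ a uniformizer of }L.\tag{6}$$

**Step 3: lifting $x$ to a regular scheme.** Embed $G$ in $GL_r(R)$ by permutation matrices. It acts freely on the $R$-scheme $GL_r$ by translation. For each subgroup $\Gamma\subset G$, choose finitely many $\Gamma$-stable affine opens $\mathcal V\subset\mathcal X'$ that cover the union of all such opens. Put
$$\mathcal Y=(\mathcal V\times_RGL_r)/\Gamma.$$
The quotient map is finite étale, so $\mathcal Y$ is regular and flat over $R$. Its generic fibre $Y$ maps to $X$. We have thus chosen finitely many schemes $\mathcal Y$.

Let $x$ be as in (6). A connected component of $x^*U'$ is $\operatorname{Spec}L'$, where $L'/L$ is unramified with Galois group some $\Gamma\subset G$. By properness we get a $\Gamma$-equivariant map $\operatorname{Spec}R_{L'}\to\mathcal X'$.

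The image of the closed point is fixed by $\Gamma$. Intersecting the translates of an affine neighbourhood gives a $\Gamma$-stable one. So the map factors through one of the chosen $\mathcal V$.

Since $R_{L'}/R_L$ is étale, Hilbert's Theorem 90 for the local ring $R_L$ gives an equivariant map $\operatorname{Spec}R_{L'}\to GL_r$. Passing to quotients, we obtain $y\in\mathcal Y(R_L)$ lying over $x$. No extension of $L$ was needed.

**Step 4: making $\varpi$ integral.** Stratify the special fibre of each $\mathcal Y$ by finitely many regular subschemes, each closed in an affine open $\operatorname{Spec}A\subset\mathcal Y$. Let $I\subset A$ be the ideal of such a stratum. Consider the deformation to the normal cone,
$$A^+=A[u,I/u]\subset A[u,u^{-1}].$$
Both $A^+[1/u]=A[u,u^{-1}]$ and $A^+/u=\operatorname{Sym}_{A/I}(I/I^2)$ are regular. So $A^+$ is regular, and it is flat and of finite type over $R$. Since $\pi\in I$, its generic fibre is $\operatorname{Spec}A_k\times\mathbb G_m$, which maps to $X\times\mathbb G_m$.

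If $y\in\mathcal Y(R_L)$ specializes into the stratum, then $y^*I\subset\varpi R_L$. Hence $(y,\varpi)$ is an $R_L$-point of $\operatorname{Spec}A^+$.

Thus $SK_1(X)$ is generated by the integral points of finitely many regular flat $R$-schemes. Theorem B gives assertion (1). Proposition 3.2 shows that $SK_1(X)$ is small, which gives (2).

**Step 5: the kernel.** Any finite set of closed points of $X$ lies on a smooth projective geometrically connected curve $C\subset X$ [AK]. So every element of $V(X)$ comes from some $V(C)$, which is finite plus divisible [Bl, Sa]. It follows that every homomorphism $SK_1(X)\to\mathbb Z_p$ kills $V(X)$.

The quotient $SK_1(X)/V(X)\subset k^\times$ has finite torsion. By Lemma 3.3, $V(X)$ is finite plus divisible.

The composite of $\rho_X$ with $\pi_1^{\rm ab}(X)\to\operatorname{Gal}(k^{\rm ab}/k)$ is the norm followed by the injective reciprocity map of $k$. Hence $\ker\rho_X\subset V(X)$. The kernel contains the divisible part of $V(X)$, because $\pi_1^{\rm ab}(X)$ is profinite. This proves (3). ∎

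For a dense open $U\subset X$, Yamazaki [Ya2] defined a reciprocity map $\rho_U$ on the tame class group $C_1(U)\cong H_c^{2d+1}(U,\mathbb Z(d+1))$.

**Corollary 4.1.** *The groups $V(U)=\ker(C_1(U)\to k^\times)$ and $\ker\rho_U$ are finite plus divisible.*

*Proof.* Let $W$ be the smooth $(d-1)$-dimensional part of $X\setminus U$. Compactly supported motivic cohomology $H_c^i(-,\mathbb Z(j))$ vanishes when $i-j$ exceeds the dimension. So localization gives an exact sequence
$$H_c^{2d}(W,\mathbb Z(d+1))\to V(U)\to V(X)\to0.$$
The first group is finite plus divisible by [GKR, Theorem 1.7(1)]. This class of groups is closed under quotients and extensions, so it contains $V(U)$. The statement for $\ker\rho_U$ follows as in Step 5. ∎

## 5. Zero-cycles

To apply Lemma 3.3 to $T(X)$ we need one more result.

**Proposition 5.1.** *Every homomorphism $\lambda:CH_0(X)\to\mathbb Z_p$ kills $T(X)$.*

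*Proof.* We may replace $k$ by a finite extension and $\lambda$ by its composite with the norm, since $\mathbb Z_p$ is torsion-free. Write $\operatorname{Tr}=\operatorname{Tr}_{k/\mathbb Q_p}$.

A *test curve* is a morphism $\phi:C\to X$ from a smooth projective connected curve with a rational point. The group $J_C(k)$ has an open subgroup of finite index isomorphic to some $\mathbb Z_p^m$. Every homomorphism $\mathbb Z_p^m\to\mathbb Z_p$ is $\mathbb Z_p$-linear. So there is a unique $\omega_C\in H^0(C,\Omega^1)$ with
$$\lambda(\phi_*z)=\operatorname{Tr}\langle\omega_C,\log z\rangle\qquad(z\in J_C(k)).\tag{7}$$
We show that enough of these forms come from a single regular form on $X$.

*Step 1: differentiability.* Take local coordinates $\sigma:B\to X(k)$ as in §3, and put $\Lambda(u)=\lambda[\sigma(u)]$. Let $C$ be the completed generic fibre of $\mathcal C_{u,v}$, and let $\mathcal N$ be the Néron model of $J_C$.

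By (4) and (7), $\langle\omega_C,p^2\operatorname{Lie}\mathcal N\rangle$ lies in the inverse different of $k$. So $p^e\omega_C$ comes from an invariant form on $\mathcal N$, where $e$ depends only on $k$. Pulling back along $\mathcal C_{u,v}\to\mathcal N$ gives $\omega_C=\sum_{i\ge0}c_is^i\,ds$ with $c_i\in p^{-e}R$. For $s\in p^2R$ we get, uniformly in $(u,v)\in B\times R^d$,
$$\Lambda(u+sv)-\Lambda(u)=\operatorname{Tr}\sum_i\frac{c_is^{i+1}}{i+1}=\operatorname{Tr}(c_0s)+O(|s|^2).$$

Thus $\Lambda$ is continuous, and $p^{-r}(\Lambda(u+p^rv)-\Lambda(u))$ converges uniformly as $r\to\infty$. The limit is continuous in $(u,v)$. It is additive in $v$, as one sees by splitting the increment $p^r(v+v')$ at $u+p^rv$. So there is a continuous map $a:B\to k^d$ with
$$\Lambda(u+w)=\Lambda(u)+\operatorname{Tr}\langle a(u),w\rangle+O(|w|^2).$$
Compare derivatives with (7) and use the nondegeneracy of the trace form. For every test curve we get
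$$\omega_C=\phi^*\Big(\sum_ia_i\,dt_i\Big)\quad\text{at each }k\text{-point mapping into }\sigma(B).\tag{8}$$

*Step 2: traces along lines.* Choose an affine open $U\subset X$ and a finite surjection $t:U\to\mathbb A^d$ that is étale over $0$. Extend $k$ so that the fibre over $0$ consists of rational points. After rescaling $t$, Step 1 applies at each of them. We get sections $\sigma_j$ with disjoint images, which exhaust the fibres over $B$, and functions $a^{(j)}:B\to k^d$.

For $\beta\in\mathcal O(U)$, put
$$b(u)=b^\beta(u)=\sum_j\beta(\sigma_j(u))\,a^{(j)}(u).$$
Choose $E\ge1$ bounding the degrees of the coefficients of a monic equation for $\beta$ over $k[t]$.

For a line $s\mapsto u+sv$ with $u\in B$, let $C\to\mathbb P^1$ be the smooth completion of the generic fibre of the pullback of $t$. Every component of $C$ has a rational point over $s=0$, so it is a test curve. By (8),
$$\operatorname{Tr}_{C/\mathbb P^1}(\beta\,\omega_C)=\langle b(u+sv),v\rangle\,ds\qquad\text{whenever }u+sv\in B.$$
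The function $\beta$ is regular over $\mathbb A^1$, and $\beta/s^E$ is regular over $\infty$. Traces of regular forms are regular. Hence
$$\langle b(u+sv),v\rangle\text{ is a polynomial in }s\text{ of degree}<E.\tag{9}$$

*Step 3: $b$ is a polynomial.* Fix $\epsilon\in\pi R$, and let $\tau_i$ be translation by $\epsilon$ in the $i$-th coordinate. By (9),
$$(\tau_i-1)^Eb_i=0,\qquad(\tau_i\tau_j-1)^E(b_i+b_j)=0\quad(i\ne j).$$
So $(\tau_j-1)^E(\tau_i\tau_j-1)^E$ kills $b_i$. Since $\tau_j-1=(\tau_i\tau_j-1)-\tau_j(\tau_i-1)$, it follows that $(\tau_j-1)^{3E}b_i=0$ for all $i,j$.

Let $\epsilon$ run through a $\mathbb Z_p$-basis of $\pi R$. Then $b$ is polynomial on the $\mathbb Z$-span of a $\mathbb Z_p$-basis of $B$. By continuity it is a polynomial on $B$ in $\mathbb Q_p$-linear coordinates.

Equivalently, $b$ is a polynomial over $\bar k$ in the algebraically independent functions $\iota(u_j)$, where $\iota$ runs over the $\mathbb Q_p$-embeddings $k\to\bar k$. For $\iota\ne\mathrm{id}$, the coefficient of $\iota(s)$ in (9) vanishes:
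$$\sum_{i,j}\frac{\partial b_i}{\partial\,\iota(u_j)}(u)\;\iota(v_j)\,v_i=0\qquad\text{for all }v.$$
The functions $\iota(v_j)v_i$ are linearly independent, so all these partial derivatives vanish. Therefore $b\in k[u]^d$.

Now let $\beta$ run through a basis of $k(X)/k(t)$ contained in $\mathcal O(U)$. Define $A_i\in k(X)$ by $\operatorname{Tr}_{k(X)/k(t)}(\beta A_i)=b_i^\beta$, and put $\Omega=\sum A_i\,dt_i$. For $u\in B$ outside a hypersurface, the matrix $(\beta(\sigma_j(u)))$ is invertible and $A_i(\sigma_j(u))=a_i^{(j)}(u)$.

By (8), there is thus a nonempty open $W\subset X(k)$ such that $\omega_C=\phi^*\Omega$ for every test curve with a rational point mapping into $W$. Indeed, these two rational forms agree at infinitely many points.

*Step 4: $\Omega$ is regular.* Suppose $\Omega$ has a pole along a prime divisor. At a general closed point $x$ of that divisor, write $\Omega=g^{-m}\Omega_0$. Here $g$ is a local equation, $m\ge1$, and $\Omega_0(x)\ne0$. Choose a tangent vector at $x$ killed by neither $dg$ nor $\Omega_0$.

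By [AK], any finite subscheme of embedding dimension at most $1$ lies on a smooth geometrically connected curve in $X$. Choose such a curve containing this tangent vector and a point of $W$. The restriction of $\Omega$ to it has a pole at $x$, yet equals the regular form $\omega_C$. This is a contradiction.

So $\Omega$ is regular, and it is the pullback of an invariant form $\eta$ on $\operatorname{Alb}_X$. Given a zero-cycle $z$ of degree zero, apply (7) to a smooth curve through its support and a point of $W$. This gives
$$\lambda(z)=\operatorname{Tr}\langle\eta,\log\operatorname{alb}(z)\rangle,$$
which vanishes on $T(X)$. ∎

**Proof of Theorem C.** The torsion of $CH_0(X)/T(X)$ embeds in the finite group $\operatorname{Alb}_X(k)_{\rm tors}$. By Proposition 5.1, Lemma 3.3 applies to $T(X)\subset CH_0(X)$.

If $X$ has a regular proper model, all its closed points are integral. Theorem B, Proposition 3.2 and Lemma 3.3(2) then give (2). Surfaces have such models by Cossart–Piltant [CP, Theorem 1.1].

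For (1), take $f:\mathcal X'\to\mathcal X$ and $U$ as in §4. The group $CH_0(\mathcal X'_k)$ is small by Proposition 3.2. Points of $U$ generate $CH_0(X)$, and $f_*f^*[x]=|G|\,[x]$ for such points. So $|G|\,CH_0(X)$ lies in the small subgroup $f_*CH_0(\mathcal X'_k)$, and Lemma 3.3(1) applies. ∎

Finally, we remove the ordinarity hypothesis from the theorem of Raskind–Spiess [RS] on Somekawa $K$-groups.

**Corollary 5.2.** *Let $A_1,\dots,A_r$, with $r\ge2$, be abelian varieties over $k$ with semi-abelian reduction. Then $K(k;A_1,\dots,A_r)$ is finite plus divisible.*

*Proof.* The product $A=\prod A_i$ has a regular projective model by Künnemann [Kü]. The map $x\mapsto\{x_1,\dots,x_r\}_{k(x)/k}$ factors through $CH_0(A)$ by Somekawa's defining reciprocity relation.

For $a_i\in A_i(L)$, the push-forward from $A_L$ of the exterior product of the cycles $[a_i]-[0]$ lies in $T(A)$. It maps to $\{a_1,\dots,a_r\}_{L/k}$. So the Somekawa group is a quotient of $T(A)$, and Theorem C(2) applies. ∎
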